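\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[parfill]{parskip}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Corollary}[subsection]{Corollary}
\newtheorem{Proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{Remarks}[subsection]{Remarks}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bo}{\boldsymbol{\omega}}

\title[A reciprocity law for Hecke eigenvalues]{Modular forms for $\GL(r,\F_q[T])$: a reciprocity law for Hecke eigenvalues}
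\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which systems of Hecke eigenvalues occur on Drinfeld cusp forms of arbitrary rank $r$. The eigenvalues of $T_{\pi,i}$ on an eigenform are the resultants of $\pi$ with a polynomial $Q_i$. We show that each of the $r-1$ twisted Cartier operators $Y\mapsto \Ca(Q_{i-1}Q_{i+1}Q_i^{-2}Y)$ fixes a non-zero rational function. Conversely, for $q>2$ and regular admissible weights, all polynomials in general position with this property come from a cusp form. As an application we obtain, in every rank, explicit eigenforms whose eigenvalues are not powers of $\pi$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The Hecke eigenvalues of Drinfeld modular forms have been hard to understand since the beginning of the theory. Already in rank two they cannot in general be read off from the expansion coefficients \cite{Ge88}. Forms with an $A$-expansion have powers of the prime $\pi$ as eigenvalues \cite{Pet}, but other eigenforms do not. B\"ockle \cite{Bo15} proved that in rank two the eigenvalues are always given by a Hecke character. This raises the question of \emph{which} characters occur.

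In higher rank, where the foundations were laid in \cite{BBP}, much less is known. Gekeler \cite{Ge25} determined the eigenvalues of the operators $T_{\pi,i}$ on the generators $g_1,\dots,g_r=\Delta$ and $h$ of the ring of modular forms. He also showed that the products $\Delta g_1^j$ with $j\le q$ are eigenforms, leaving their eigenvalues open. Gezmi\c{s} and \"Ulkem \cite{GU} constructed an infinite family of cuspidal eigenforms. All the eigenvalues found in these two papers are powers of $\pi$. B\"ockle, Gr\"af and Kaiser \cite{BGK} computed slopes in rank three.

The purpose of this article is to give a reciprocity law in arbitrary rank. Let $\theta$ be the image of $T$ in $C_\infty$. For a monic $Q\in C_\infty[T]$ put $\chi_Q(\pi)=\prod_{Q(w)=0}\pi(w)$, and let $\Ca$ be the Cartier operator, $\Ca(\sum c_mT^m)=\sum c_{qm+q-1}T^m$. We prove the following.

\emph{The eigenvalues of a cuspidal eigenform of rank $r$ and weight $k$ are, for almost all $\pi$, of the form $\chi_{Q_1}(\pi),\dots,\chi_{Q_r}(\pi)$ with $Q_r=(T-\theta)^k$. With $Q_0=1$, each of the equations}
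\begin{equation*}\tag{$*$}
\Ca\Big(\frac{Q_{i-1}Q_{i+1}}{Q_i^2}\,Y_i\Big)=Y_i\qquad(1\le i<r)
\end{equation*}
\emph{has a solution $0\neq Y_i\in C_\infty(T)$} (Theorem \ref{necessary}). This holds for all $q$, $r$, $k$ and all cuspidal eigenforms.

\emph{Conversely, let $q>2$. If $Q_1,\dots,Q_{r-1}$ are in general position, their orders at $\theta$ satisfy an explicit digit condition, and their degrees satisfy the necessary congruences, then the solvability of $(*)$ implies that they come from a cusp form of weight $k$} (Theorem \ref{converse}).

For such polynomials, the existence of a modular form is thus decided by $r-1$ linear equations in one variable. For instance, in every rank the eigenvalue of $T_{\pi,1}$ on $\Delta g_1$ is $\pi(\theta)^{q-2}\pi(2\theta^q-\theta)$ for almost all $\pi$, if $q$ is odd (Corollary \ref{example}). Our interest is in $r\ge3$, where the equations are coupled; rank two, with general coefficients, enters as a step of the proof. The converse is not proved for degenerate polynomials or singular weights, and we say nothing about multiplicities; see \ref{final}.

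Several ingredients come from earlier work. The vanishing of residues that $(*)$ imposes is the Bethe equation of the $\mathfrak{gl}_r$ Gaudin model \cite{MV}, with extra sites at the zeros of the $Y_i$. Cartier equations of this shape occur for nilpotent indigenous bundles \cite{Mo}, \cite{BW}. Coefficient modules with several variables go back to Pellarin \cite{Pel}, and the passage to composition factors was used in rank two in \cite{BGP}. Propositions \ref{cusp} and \ref{expansion}(i) are auxiliary. In rank two they correspond to results of Teitelbaum \cite{Te} and B\"ockle \cite{Bo15}; for the rank three version of the first, compare Gr\"af's conjecture recalled in \cite{BGK}. We include proofs of both. Finally, the converse uses a principle familiar from modularity lifting: the support of a Hecke module is a union of irreducible components.

The plan is as follows. Section \ref{S1} introduces Hecke modules $H(V)$ which vary algebraically with points $z_a$ of the affine line, and Section \ref{S2} places the cusp forms among them. In Section \ref{S3} we expand along parabolic subgroups, which produces the $Q_i$ and attaches an eigensystem of rank two to each simple root. In Section \ref{S4} we construct $Y_i$ from the logarithmic derivative of a period, and prove its rationality by the method of Borel and Dwork \cite{Dw}. In Section \ref{S5} we show that the solutions of $(*)$, for varying $z_a$, form an irreducible variety, and that this variety meets the Hecke spectrum in an Eisenstein point. Section \ref{S6} contains the main theorems and the examples.

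\textbf{Notation.} $\F=\F_q$ has characteristic $p$, and $r\ge2$. The symbols $A=\F[T]$, $K$, $K_\infty$, $O_\infty$, $C_\infty$, $\Psi$, $\Omega$, $\mathbf F$, $\mathbf{F}_{\mathbf 0}$ and $S_{k,\ell}$ are as in \cite{Ge25}, but the image of $T$ in $C_\infty$ is written $\theta$. Further:

\begin{tabular}{rl}
$\Gamma$, $G$ & the groups $\SL(r,A)$ and $\SL(r,\F)$;\\
$\pi$ & a monic prime of $A$;\\
$S_k$ & $=\bigoplus_\ell S_{k,\ell}$, the cusp forms of weight $k$ for $\Gamma$;\\
$L$ & an algebraically closed field containing $\F$, enlarged when needed;\\
$Q^{(j)}$ & the polynomial $Q$ with its coefficients raised to the power $q^j$.
\end{tabular}

The \textbf{orbit} of $x\in L$ is $\{x^{q^j}\mid j\in\mathbb Z\}$. A rational function is \textbf{monic} if it is a quotient of monic polynomials.

\section{The starting point}\label{S1}

\subsection{The Cartier operator}\label{cartier}
We let $\Ca$ act $L$-linearly on $L((T^{-1}))$. It satisfies
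\begin{equation}\label{semilinear}
\Ca(f(T^q)g)=f\,\Ca(g),\qquad\text{hence}\qquad \Ca(g/Q)=\Ca(gQ^{q-1})/Q^{(1)},
\end{equation}
and so preserves $L(T)$. We use the following elementary facts.
\begin{itemize}
\item $\ord_{x^q}\Ca(g)\ge\lfloor \ord_x(g)/q\rfloor$. A simple pole of $g$ at $x$ gives a simple pole of $\Ca(g)$ at $x^q$ with the same residue.
\item $\deg\Ca(g)\le(\deg g+1)/q-1$. If $q$ divides $\deg g+1$, equality holds and the leading coefficient is preserved.
\item $\Ca(x'/x)=x'/x$ for $x\in K_\infty^*$, where $x'=dx/dT$.
\end{itemize}
A monic $\psi\in L(T)$ is \textbf{solvable} if $\Ca(\psi Y)=Y$ has a solution $0\neq Y\in L(T)$.

\subsection{Characters}
For monic $\psi$ and $a\in A$ prime to its divisor, put $\chi_\psi(a)=\prod_x a(x)^{\ord_x\psi}$. If $q-1$ divides $\deg\psi$, then $\chi_\psi(\pi)=\prod_{\pi(c)=0}\psi(c)$. We write $\psi\sim\psi'$ if $\chi_\psi(\pi)=\chi_{\psi'}(\pi)$ for almost all $\pi$. For $w\in L$ transcendental over $\F$, let
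\[
\nu_w(\psi)=\sum_{j\in\mathbb Z}q^j\ord_{w^{q^j}}\psi .
\]

\begin{Lemma}\label{equiv}
We have $\psi\sim\psi'$ if and only if $\psi'=\psi f(T^q)/f(T)$ for some monic $f\in L(T)$. Consequently $\deg\psi \bmod (q-1)$, the numbers $\nu_w(\psi)$, and solvability depend only on the class of $\psi$.
\end{Lemma}

\begin{proof}
(i) Let $w_1,\dots,w_m$ be transcendental over $\F$ and in distinct orbits, and let $0\ne S\in A$. The points $(a(w_1),\dots,a(w_m))$ with $a\in SA$ are Zariski dense in $L^m$. Otherwise a non-zero $\F$-linear polynomial would vanish on them. This gives a relation $\sum c_{n,j}\,a(w_n^{q^j})=0$ for all $a\in SA$, which Vandermonde's determinant excludes. Hence a polynomial of given degree that vanishes on the points with $\deg a$ below a suitable bound is zero. Translating, we see that the monic $a\equiv1 \pmod S$ also give a dense set.

(ii) Clearly $f(T^q)/f(T)\sim1$. Modulo such functions, we may replace a root $x$ by the $q$-fold root $x^{1/q}$. So let $\psi\sim1$ have at most one zero or pole in each orbit. Then $\chi_\psi(a)=1$ for all monic $a$ prime to some $S$, which we take to vanish at the algebraic zeros and poles. By (i) there are no transcendental ones. By the Chinese remainder theorem, the order of $\psi$ at a point $\zeta$ of degree $d$ is divisible by $q^d-1$. Finally $(T-\zeta)^{q^d-1}$ is of the form $f(T^q)/f(T)$.

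(iii) If $Y$ is a solution for $\psi$, then $Yf$ is one for $\psi f(T^q)/f(T)$.
\end{proof}

\begin{Lemma}\label{solutions}
Let $\psi$ be monic of degree $(q-1)(n+1)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Polynomial solutions have degree $\le n$. If $\psi$ is a polynomial and $n\ge0$, there is a non-zero one.
\item Suppose that the poles of $\psi$ have order $\le2$, that no zero or pole lies in $\overline\F$ or equals $w^{q^j}$ with $w$ a pole and $j\ge1$, and that $\chi_\psi(\pi)\ne1$ for all $\pi$. Then every rational solution is a polynomial.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) The bound follows from \ref{cartier}. If $\psi$ is a polynomial, $Y\mapsto\Ca(\psi Y)$ acts on the polynomials of degree $\le n$ and preserves the coefficient of $T^n$. So it has the eigenvalue $1$.

(ii) Suppose $Y$ has a pole in a transcendental orbit. Choose such a pole $y$ with $Y$ regular at $y^{1/q}$. Then $y^{1/q}$ is a pole of $\psi$, and $y$ is a simple pole of $Y$. As $\psi$ is a unit at $y,y^q,y^{q^2},\dots$, all these points are poles of $Y$, which is absurd. On the set of roots of a prime $\pi$, the function $\psi$ is a unit. Hence the poles of $Y$ there are simple, and their residues are unchanged by multiplication with $\chi_\psi(\pi)$. So they vanish.
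\end{proof}

\subsection{Steinberg modules}\label{steinberg}
Let $\St(K)$ and $\St=\St(\F)$ be the Steinberg modules of $\GL(r,K)$ and $\GL(r,\F)$ over $\F_p$. They are generated by the symbols $[a_1,\dots,a_r]$ of bases. The relations say that the symbol is alternating, is invariant under scaling each $a_j$, and satisfies the cocycle relation \cite{LS}. The $G$-module $\St$ is irreducible, self-dual and projective. The standard symbol generates $\St(K)$ over $\Gamma$ \cite{AR}.

Let $B^-$ be the lower triangular group. Let $\St^\infty$ be the space of locally constant $\F_p$-valued functions on $\GL(r,K_\infty)/B^-$, modulo the sum of those that come from partial flag varieties. By \cite{BS}:
\begin{itemize}
\item extension by zero identifies $\St^\infty$ with the compactly supported locally constant functions on the upper unitriangular group;
\item $\St^\infty$ is the top cohomology with compact support of the Bruhat--Tits building. The natural pairing $\langle\,,\rangle$ with a symbol in $\St(K)$ is summation over the corresponding apartment.
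\end{itemize}
The functions that factor through the finite flag variety give a copy of $\St$ in $\St^\infty$. Its elements are supported on the chambers at the standard vertex $v_0$, and it pairs perfectly with $\St(\F)\subset\St(K)$.

\subsection{The Hecke modules $H(V)$}
A \textbf{coefficient module} is a tensor product $V=\bigotimes_aV_a(z_a)$. Here the $V_a$ are homogeneous polynomial representations of $\GL(r)$ over $L$, the \textbf{sites} $z_a$ lie in $L$, and a matrix over $L[T]$ acts on $V_a(z_a)$ through its value at $z_a$. Let $\mathcal D_{\pi,i}=\Gamma\diag(\pi,\dots,\pi,1,\dots,1)\Gamma$, with $i$ entries $\pi$. We put
\[
H(V)=(\St(K)\otimes V)_\Gamma,\qquad T_{\pi,i}=\sum_{\delta\in\Gamma\backslash\mathcal D_{\pi,i}}\delta .
\]
On modules of $\Gamma$-invariants, $T_{\pi,i}$ is the sum over $\mathcal D_{\pi,i}/\Gamma$. These operators commute. An element $f$ has \textbf{type} $\ell$ if $\gamma f=(\det\gamma)^\ell f$ for $\gamma\in\GL(r,A)$. The decomposition into types is Hecke stable.

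An \textbf{eigensystem} is a tuple $\chi=(\chi_1,\dots,\chi_r)$ such that some $f\ne0$ satisfies $T_{\pi,i}f=\chi_i(\pi)f$ for all $i$ and almost all $\pi$. Systems that agree for almost all $\pi$ are identified. For monic polynomials $Q_1,\dots,Q_r$, and $Q_0=1$, we write
\[
\chi_{\mathbf Q}=(\chi_{Q_1},\dots,\chi_{Q_r}),\qquad\psi_i=Q_{i-1}Q_{i+1}/Q_i^2\quad(1\le i<r).
\]

\begin{Lemma}\label{embedding}
The rule $x\otimes v\mapsto\sum_{\gamma\in\Gamma}\langle\gamma x,\cdot\,\rangle\gamma v$ defines a Hecke equivariant injection $H(V)\to\Hom_\Gamma(\St^\infty,V)$. It induces isomorphisms
\[
(\St\otimes V)_G\cong H(V)\cong\Hom_G(\St,V).
\]
\end{Lemma}

\begin{proof}
Each vertex of the building has finite stabilizer in $\Gamma$ and is equivalent to only finitely many vertices of the standard apartment. So the sum is finite on each element of $\St^\infty$. Equivariance is formal. The vertex $v_0$ has stabilizer $G$ and is equivalent to no other vertex of that apartment. Therefore the composite
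\[
(\St\otimes V)_G\to H(V)\to\Hom_\Gamma(\St^\infty,V)\to\Hom_G(\St,V)
\]
is the norm map of $G$. It is bijective because $\St$ is projective, and the first arrow is surjective by \ref{steinberg}.
\end{proof}

\subsection{}\label{special}
It follows that $H$ is exact. So the eigensystems of $H(V)$ are those of the composition factors of $V$. If the $z_a$ are indeterminates, $H(V)$ is a free $L[z]$-module whose formation commutes with base change.

Let $\widetilde L\supset L$ be algebraically closed, with a place $\widetilde L\to L$ over $L$ that takes sites $\tilde z_a$ to $z_a$. Triangularizing over the valuation ring shows that the eigensystems for $z$ are exactly the reductions of those for $\tilde z$. If such a system is $\chi_{\mathbf Q}$, then all roots of the $Q_i$ are integral. Indeed, a non-integral root makes $\chi_{Q_i}(\pi)$ non-integral for almost all $\pi$, because an integral $w$ makes $\pi(w)$ a non-unit for at most one $\pi$. Solvability of $\psi_i$ is preserved under reduction: scale $Y$ to Gauss norm $1$ and use \eqref{semilinear}.

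\subsection{}\label{tree}
Let $r=2$. Then $\Hom_\Gamma(\St^\infty,V)$ consists of the equivariant harmonic cocycles $\mu$ on the tree, or equivalently the equivariant measures of total mass zero on $\mathbb P^1(K_\infty)$. The ray $v_0,v_1,\dots$ towards $\infty$, with edges $\varepsilon_m=(v_m,v_{m+1})$, is a fundamental domain. With $u(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, harmonicity gives
\begin{equation}\label{ray}
\mu(\varepsilon_m)=\sum_{b\in TA,\ \deg b\le m}u(b)\,\mu(\varepsilon_0).
\end{equation}
Hence $\St$ generates $\St^\infty$ over $\Gamma$, and $H(V)=\Hom_\Gamma(\St^\infty,V)$ in this case.

\section{Cusp forms}\label{S2}

\subsection{}
As in \cite{Ge25} 3.5, we regard $f\in S_k$ as a $\Gamma$-invariant function on $\Psi$, homogeneous of degree $-k$. With $(gf)(\bo)=f(g^{-1}\bo)$, the operator $T_{\pi,i}$ above is the operator $T_{(\pi),i}$ of \cite{Ge25}, and the two notions of type agree. We have
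\begin{equation}\label{ring}
\textstyle\bigoplus_kS_k=h\,C_\infty[g_1,\dots,g_{r-1},h].
\end{equation}
For $k\ge r$ let $D^{k-r}$ be the divided power of the standard representation. We view it as the space of homogeneous hyperdifferential operators of order $k-r$ in $\bo$ with constant coefficients. Put $L=C_\infty$ and $V_k=(D^{k-r}\otimes\det)(\theta)$.

\begin{Proposition}\label{cusp}
There is an isomorphism $H(V_k)\cong S_k$ compatible with Hecke operators and types.
\end{Proposition}

\begin{proof}
(i) For a basis $a_1,\dots,a_r$ of row vectors over $K$ and $D\in D^{k-r}$, put
\[
\kappa([a_1,\dots,a_r]\otimes D)=D\Big(\frac{\det(a_1,\dots,a_r)}{(a_1\bo)\cdots(a_r\bo)}\Big).
\]
The fraction satisfies the Steinberg relations, so $\kappa$ is a well-defined equivariant map on $\St(K)\otimes V_k$. Its image is spanned by the fractions $\prod(a_j\bo)^{-m_j}$ with $m_j\ge1$ and $\sum m_j=k$.

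Consider the Poincar\'e series $\sum_{\gamma\in\Gamma}\gamma\kappa(y)$, where we may assume that the $a_j$ are the standard basis. It converges on $\Omega$, since $|a\bo|\ge\text{const}\cdot|a|$ on each affinoid. On $\mathbf F$ each term has absolute value $\le|\omega_1|^{-1}$, so the sum is a cusp form. We obtain a map $H(V_k)\to S_k$, which respects Hecke operators and types.

(ii) The analogous map $\kappa_0$ on $\St\otimes V_k$, formed over $\F$, is injective; compare \cite{BV}. Indeed, let $\varphi$ be a homogeneous polynomial of degree $k-r$. Integration by parts shows that the iterated residue of $\varphi\,\kappa_0(x\otimes D)\,d\bo$ along a flag is $\pm D(\varphi)$ times the coefficient of that flag in $x$.

(iii) On $\mathbf F_{\mathbf 0}$ we have $|a\bo|=|a|$. So for $y\in\St\otimes V_k$ defined over $\F$, the terms with $\gamma\notin G$ have absolute value $<1$, and the Poincar\'e series reduces to $\kappa_0(\sum_{g\in G}gy)$. By (ii) and Lemma \ref{embedding}, the map $H(V_k)\to S_k$ is injective.

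(iv) By partial fractions, the image of $\kappa_0$ contains all products of $k$ factors $(a\bo)^{-1}$ in which the $a$ span $\F^r$. Let $\bar h$ be the inverse Moore determinant of $\bo$, and let $\bar g_i$ be the coefficient of $X^{q^i}$ in $X\prod_{0\ne a\in\F^r}(1-X/a\bo)$. Then the image contains the part of degree $-k$ of $\bar h\,\F[\bar g_1,\dots,\bar g_{r-1},\bar h]$. These $r$ generators are $G$-invariant and, by Dickson's theorem, algebraically independent. Comparison with \eqref{ring} gives $\dim H(V_k)\ge\dim S_k$.
\end{proof}

\section{Expansions along parabolic subgroups}\label{S3}

\subsection{}\label{setup}
Let $MU$ be a group of upper block triangular matrices, with Levi factor $M$ and unipotent radical $U$. We consider the following cases.
\begin{itemize}
\item \textbf{Case $0$}: $M$ is the diagonal torus. We put $\St_M^\infty=\F_p$ and $\Gamma_M=1$.
\item \textbf{Case $i$}, for $1\le i<r$: $M$ has a single $2\times2$ block, in rows $i$ and $i+1$. Here $\St_M^\infty$ is the module $\St^\infty$ of rank two, and $\Gamma_M=\SL(2,A)$.
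\end{itemize}
Put $d_j(a)=\diag(a,\dots,a,1,\dots,1)$, with $j$ entries $a$. It is central in $M$ for $j\neq i$. In case $i\ge1$, embed $2\times2$ matrices by
\[
\iota(g)=\diag(\det g,\dots,\det g,\,g,\,1,\dots,1).
\]

By \ref{steinberg}, $\St^\infty\cong C_c^\infty(U(K_\infty))\otimes\St_M^\infty$. So $f\in H(V)$ and $s\in\St^\infty_M$ define a $U(A)$-equivariant $V$-valued measure $\mu_{f,s}$ on $U(K_\infty)$. The group $U(T^{-1}O_\infty)$ is a fundamental domain for $U(A)$.

Let $\cP$ be the space of maps $\varphi\colon U(L((T^{-1})))\to V^*$ such that
\begin{itemize}
\item $\varphi(\nu\xi)=\varphi(\xi)\circ\nu^{-1}$ for $\nu\in U(L[T])$;
\item on $U(T^{-1}L[[T^{-1}]])$, the map $\varphi$ is a polynomial in finitely many Laurent coefficients of the entries.
\end{itemize}
If $m\in M$ has polynomial entries and $mU(L[T])m^{-1}\subset U(L[T])$, it acts on $\cP$ by $(\varphi|m)(\xi)=\varphi(m\xi m^{-1})\circ m$. This applies to $d_j(a)$ for $j\ne i$, and to $\iota(g)$. We have $\cP=\bigoplus\cP_\be$, where $\be=(e_j)_{j\ne i}$ and $d_j(c)$ acts on $\cP_\be$ as $c^{e_j}$ for $c\in L^*$. Define
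\[
I_f(s\otimes\varphi)=\int_{U(A)\backslash U(K_\infty)}\varphi\,d\mu_{f,s}.
\]
This is a linear form on $(\St_M^\infty\otimes\cP)_{\Gamma_M}$. It is non-zero if $f\neq0$, since every locally constant function on $U(T^{-1}O_\infty)$ is a polynomial.

\begin{Lemma}\label{hecke}
Let $\varphi\in\cP_\be$, and let $\deg\pi$ be large in terms of $\be$. Then
\begin{align*}
I_{T_{\pi,j}f}(s\otimes\varphi)&=I_f(s\otimes\varphi|d_j(\pi))&&(j\ne i),\\
I_{T_{\pi,i}f}(s\otimes\varphi)&=\textstyle\sum_\delta I_f(\delta^{-1}s\otimes\varphi|\iota(\delta))&&(i\ge1),
\end{align*}
where $\delta$ runs through $\mathcal D_{\pi,1}/\SL(2,A)$ in rank two.
\end{Lemma}

\begin{proof}
The cosets $\mathcal D_{\pi,j}/\Gamma$ are the points of a Grassmannian over $A/\pi$. Its orbits under $U(A)$ have representatives $m=\gamma d$, where $\gamma\in\iota(\Gamma_M)$ and $d$ is diagonal with entries $1$ and $\pi$. By unfolding, the orbit of $m$ contributes
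\[
\int_{U(T^{-1}O_\infty)}\ \sum_\nu\varphi(m\nu\xi m^{-1})\circ m\nu\ \ d\mu_{f,m^{-1}s}(\xi),
\]
where $\nu$ runs through $(U(A)\cap m^{-1}U(A)m)\backslash U(A)$.

Representatives for $\nu$ are the matrices with arbitrary entries of degree $<\deg\pi$ in those positions $(a,b)$ of $U$ where $d_{aa}=1$ and $d_{bb}=\pi$, and with no other entries off the diagonal. If there is such a position, the $\nu$ are parametrized by an $\F$-space of dimension $\ge\deg\pi$. The summand is a polynomial on this space. Its degree is bounded in terms of $\be$, because it is homogeneous under the cocharacter $\prod_{j\ne i}d_j(c)$, which has positive weights on $U$. A polynomial of degree $<(q-1)n$ has sum zero over $\F^n$. So only the $m$ without such a position contribute. These are $d_j(\pi)$ if $j\neq i$, and the $\iota(\delta)$ if $j=i$.
\end{proof}

\subsection{}
Let $b_{a,j}$ be the minimum of $\mu_1+\dots+\mu_j$ over the weights $\mu$ of $V_a$. Put
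\[
Z_j=Z_j(V)=\prod_a(T-z_a)^{b_{a,j}}.
\]
A scalar matrix $\pi$ acts on $V$ as $\chi_{Z_r}(\pi)$.

\begin{Proposition}\label{expansion}
\begin{enumerate}[label=\textup{(\roman*)}]
\item In case $0$, let $I\ne0$ be a linear form on $\cP_\be$ with $I(\varphi|d_j(\pi))=\chi_j(\pi)I(\varphi)$ for all $j$ and almost all $\pi$. Then $\chi=\chi_{\mathbf Q}$ for monic polynomials $Q_j$ of degree $e_j$ that are divisible by $Z_j$, with $Q_r=Z_r$. In particular, every eigensystem of $H(V)$ has this form. For an eigenform of type $\ell$ we have $\deg Q_j\equiv j\ell \pmod{q-1}$, and so $q-1$ divides each $\deg\psi_i$.
\item Let $\chi_{\mathbf Q}$ be an eigensystem of $H(V)$ and $1\le i<r$. Then $(\chi_{Q_i},\chi_{Q_{i-1}Q_{i+1}})$ is an eigensystem of $H(W)$ for some coefficient module $W$ of rank two.
\end{enumerate}
\end{Proposition}

\begin{proof}
We treat the cases together. Given an eigenform $f$, choose $\be$ such that $I=I_f$ is non-zero in degree $\be$. For a module $E$ over the matrices $d_j(a)$ and $\iota(g)$, let $\mathcal N(E)=(\St_M^\infty\otimes E)_{\Gamma_M}$. Let the $T_{\pi,j}$ act on it by the formulas of Lemma \ref{hecke}. Let $\mathfrak a$ be the ideal generated by the $T_{\pi,j}-\chi_j(\pi)$ with $\deg\pi$ large. The form $I$ shows that $\mathfrak a\mathcal N(\cP_\be)\ne\mathcal N(\cP_\be)$.

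Filter $\cP_\be$ by the order of vanishing at $\xi=1$. This filtration is finite and stable, and on the graded pieces only the linear part of the action remains. By the residue pairing, the linear coordinates on a block $U'$ of $U$ form the module $U'^*\otimes L[T]$. Hence each graded piece is a quotient of a finite sum of modules
\[
E=U_1^*\otimes\dots\otimes U_n^*\otimes\Big(\bigotimes_aW_a(z_a)\Big)^*\otimes L[w_1,\dots,w_n].
\]
Here the $U_\nu$ are blocks of $U$, a matrix acts on $U_\nu^*$ through its value at $w_\nu$, and $W_a\subset V_a$ is a weight space for the centre of $M$.

As $\mathcal N$ is right exact, $\mathcal N(E)/\mathfrak a\mathcal N(E)\ne0$ for one such $E$. This quotient is finitely generated over $L[w_1,\dots,w_n]$, by \ref{tree}. So it has a non-zero fibre at some point $w\in L^n$. Let $E_w$ be the fibre of $E$ at $w$.

In case $0$, the element $d_j(\pi)$ acts on $E_w$ by the scalar $\chi_{Q_j}(\pi)$, where
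\[
Q_j=\prod_a(T-z_a)^{\mu_{a,1}+\dots+\mu_{a,j}}\prod_\nu(T-w_\nu).
\]
Here $\mu_a$ is the weight of $W_a$, and $\nu$ runs through the indices for which $U_\nu$ is a position $(b,c)$ with $b\le j<c$. Clearly $\deg Q_j=e_j$. For $c\in\F^*$ we have $I_{d_j(c)f}=c^{e_j}I_f$ on $\cP_\be$, which gives the congruence. This proves (i).

In case $i\ge1$, the dual $W$ of $E_w$ is a coefficient module of rank two via $\iota$, and $H(W)$ is dual to $\mathcal N(E_w)$. Since $\iota(\pi\cdot1)=d_{i-1}(\pi)d_{i+1}(\pi)$, assertion (ii) follows.
\end{proof}

\section{Periods and the Cartier equations}\label{S4}

\begin{Theorem}\label{solvable}
Let $V$ be a coefficient module of rank $r$ and $\chi_{\mathbf Q}$ an eigensystem of $H(V)$. Then $\psi_1,\dots,\psi_{r-1}$ are solvable.
\end{Theorem}

The proof occupies this section.

\subsection{Reductions}
By Proposition \ref{expansion}(ii) and Lemma \ref{equiv}, we may assume $r=2$. Write $T_\pi=T_{\pi,1}$, $Q=Q_1$, $P=Z_2$ and $\psi=P/Q^2$, so that $\deg\psi=(q-1)e$ with $e\in\mathbb Z$.

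Every irreducible polynomial representation is a subquotient of a tensor power of the standard one. So by \ref{special} we may take $V=\bigotimes_{a=1}^NL^2(z_a)$, and $N\ge1$ because $H(L)=0$. Again by \ref{special}, we may take $z_a=sy_a$, where the $y_a$ are algebraically independent elements of an algebraically closed field $L'$ and $s$ is transcendental over $L'$.

If $Q\sim1$, then $\psi\sim P$ is solvable by Lemma \ref{solutions}(i). If $\psi\sim1$, it is solvable because $\Ca(1/T)=1/T$. We exclude these two cases.

Let $\mu\ne0$ be an eigenform of some fixed type. Let $\mathcal F$ be a finite extension of $L'(s)$ over which $\mu$ and the roots of $Q$ are defined. Choose a place $v$ of $\mathcal F$ above $s=0$, with ring $O$ and maximal ideal $\fm$, and scale $\mu$ to be integral.

By \ref{special}, $Q\in O[T]$. Its reduction $\bar Q$ gives an eigensystem for the sites $z_a=0$, so $\chi_{\bar Q}$ takes values in a finite field. Hence a power of $\bar Q$ is $\sim1$, and by Lemma \ref{equiv} the roots of $\bar Q$ lie in $\overline\F$. Fix a monic squarefree $S\in TA$ and $b\ge1$ such that $\bar Q$ divides $S^b$.

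The summands in \eqref{ray} are polynomials of degree $\le N$ on $\F^m$. Therefore
\begin{equation}\label{support}
\mu(\varepsilon_m)=0\qquad(m>N).
\end{equation}

\subsection{The period class}
Let $\sigma(x)=(x,1)$ if $|x|\le1$, and $\sigma(x)=(1,x^{-1})$ otherwise. For $g\in\GL(2,K_\infty)$ define $j(g,x)\in K_\infty^*$ by $g\sigma(x)=j(g,x)\sigma(gx)$. Put
\[
\vartheta(\gamma)=\int_{\mathbb P^1(K_\infty)}\frac{j'}{j}(\gamma^{-1},x)\,d\mu(x)\ \in V((T^{-1}))\qquad(\gamma\in\Gamma).
\]
Each Laurent coefficient is the integral of a locally constant function. The map $\vartheta$ is a cocycle, and its values are fixed by $\Ca$. As $j$ is a cocycle for all of $\GL(2,K_\infty)$, the passage from $\mu$ to the class of $\vartheta$ commutes with the $T_\pi$, over any ring of coefficients.

\begin{Lemma}\label{nonzero}
There is a cycle $c\in Z_1(\Gamma,V^*)$, defined over $O$, with $\vartheta(c)\ne0$.
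\end{Lemma}

\begin{proof}
Up to sign, the coefficient of $T^{-1}$ in $\vartheta(\gamma)$ is the sum of $\mu$ along the path from $v_0$ to $\gamma v_0$. Suppose that this cocycle is a coboundary. Then $\mu=d\phi$ for an equivariant $V$-valued function $\phi$ on the vertices.

By part (i) of the proof of Lemma \ref{equiv}, the invariants of $u(A)$ in $V$ are the highest weight line. In particular $V^\Gamma=0$. So $\phi$ is unique, and is an eigenfunction with eigenvalues $\chi_Q(\pi)$. By \eqref{support}, $\phi(v_m)$ is constant for $m>N$, and its value $\phi_\infty$ is fixed by $u(A)$. For large $m$, the upper triangular coset representatives give
\[
(T_\pi\phi)(v_m)=(q^{\deg\pi}\chi_P(\pi)+1)\phi_\infty=\phi_\infty .
\]
As $Q\not\sim1$, we get $\phi_\infty=0$.

Now scale $\phi$ to be integral with non-zero reduction $\bar\phi$ modulo $\fm$. Harmonicity of $\mu$ says that $\bar\phi$ at a vertex is the sum of its values at the neighbours. Since $u(TA)$ acts trivially modulo $\fm$, this reads
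\[
\bar\phi(v_m)=\bar\phi(v_{m+1})+q\bar\phi(v_{m-1})=\bar\phi(v_{m+1})\qquad(m\ge1).
\]
So $\bar\phi(v_m)=0$ for $m\geq1$, and then also for $m=0$, a contradiction. The lemma follows because $H^1(\Gamma,V)$ is dual to $H_1(\Gamma,V^*)$.
\end{proof}

\subsection{}
Write $\psi=T^{(q-1)e}\psi_0$ and
\[
\Pi=T^{-e}\prod_{j\ge0}\psi_0(T^{q^j})\in O((T^{-1}))^*,\qquad\text{so that}\quad\Pi=\psi\,\Pi(T^q).
\]
As $\psi\not\sim1$, we can fix a prime $\pi_0\nmid S$ with $T_{\pi_0}\mu=\chi_Q(\pi_0)\mu$ and $\alpha=\chi_Q(\pi_0)^2-\chi_P(\pi_0)\neq0$. Put
\[
Y=\alpha\,\vartheta(c)/\Pi\ \in O((T^{-1})).
\]
Then $Y\ne0$, and $\Ca(\psi Y)=Y$ by \eqref{semilinear}. It remains to prove that $Y$ is rational.

\begin{Lemma}\label{algebraic}
For $n\ge N+2$ and $O_n=O/\fm^n$, the reduction of $Y$ lies in $O_n[T,S^{-1}]$.
\end{Lemma}

\begin{proof}
(i) Let $X$ be the complete Drinfeld modular curve of full level $T^n$. It is smooth over $A[T^{-1}]$, with \'etale cusps \cite{Dr}, \cite{Le}. Let $\Jac$ be its Jacobian. We need three facts.
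\begin{enumerate}[label=(\alph*)]
\item Over $K_\infty$, $X$ is a disjoint union of Mumford curves, one of which compactifies $\Gamma(T^n)\backslash\Omega^2$. The Jacobian is $\Hom(\Lambda,\mathbb G_m)/\Lambda$, where $\Lambda$ is the first homology of the dual graphs. Let $\gamma\in\Gamma(T^n)$, and let $\rho$ be a cycle supported on simplices with trivial stabilizer. Their period is, up to inversion, the multiplicative integral of $(x-\gamma\tau)/(x-\tau)$ against $\rho$, for any $\tau\in\Omega^2$ \cite{GR}, \cite{Lo}. The integrand may be replaced by $j(\gamma^{-1},x)$, as the quotient is a constant times a function $g(\gamma^{-1}x)/g(x)$.
\item Modulo $\pi\ne T$, the operator $T_\pi$ is the sum of Frobenius and Verschiebung, up to diamond operators \cite{Dr}. So on the geometric $p$-torsion points of that fibre, Frobenius is $T_\pi$ times a diamond operator.
\item All fibres of $\Jac$ over $A[T^{-1}]$ are ordinary. Indeed, each geometric component of $X$ is a Galois $p$-cover of the rational curve of level $T$, \'etale outside the cusps. By the Deuring--Shafarevich formula \cite{Cr}, its $p$-rank is the same in all fibres. The generic fibre is ordinary by (a).
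\end{enumerate}

(ii) By (c) there is an extension $0\to\Hom(E,\mu_p)\to\Jac[p]\to E\to0$ over $A[T^{-1}]$, with $E$ \'etale. By (a), $E=\Lambda/p$ over $K_\infty$. Let $A'\subset K_\infty$ be a finite \'etale Galois extension of $A[S^{-1}]$ that splits $E$. The class of the extension gives a Galois equivariant pairing
\[
\beta\colon E\times E\longrightarrow H^1_{\mathrm{fl}}(A',\mu_p)\xrightarrow{\ d\log\ }A'\,dT=A'.
\]
A correspondence and its transpose are adjoint for $\beta$. In $K_\infty$, the pairing $\beta$ is the logarithmic derivative of the period pairing.

(iii) Let $V_n$ be the reduction of $V$ to $O_n$, on which $\Gamma(T^n)$ acts trivially. By \eqref{support}, the reduction of $\mu$ is supported on simplices with trivial stabilizer in $\Gamma(T^n)$. So it is a $V_n$-valued cycle on the quotient graph. Twist $V_n$ by a power of $\det \bmod T$ that cancels the type of $\mu$. Then $\mu$ extends to an element of $\Lambda\otimes V_n$ invariant under $\GL(2,A/T^n)$.

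The operator $T_\pi^tT_\pi$ is not affected by this twist or by diamond operators. It acts on $\mu$ as $\chi_Q(\pi)^2/\chi_P(\pi)$. By (b), for $x\in E$ and almost all $\pi$,
\[
\mathrm{Frob}_\pi\,\beta(x,\mu)=\beta(x,T_\pi^tT_\pi\mu)=\chi_\psi(\pi)^{-1}\beta(x,\mu).
\]

(iv) The coefficients of $P$ and $Q$ generate a finite subring $O'$ of $O_n$, and $\psi$ is a unit in $A[S^{-1}]\otimes O'$. By Lang's theorem, the equation $\Pi=\psi\,\Pi(T^q)$ defines a finite \'etale torsor over $A[S^{-1}]$. So after enlarging $A'$ we have $\Pi\in(A'\otimes O')^*$. Iterating the equation gives $\mathrm{Frob}_\pi\,\Pi=\chi_\psi(\pi)^{-1}\Pi$. By Chebotarev's theorem, $\beta(x,\mu)/\Pi$ is Galois invariant. With $\mathcal K=\Pi\,O_n[T,S^{-1}]$, fact (a) now gives
\[
\vartheta(\gamma)\in V_n\otimes\mathcal K\qquad(\gamma\in\Gamma(T^n)).
\]

(v) Hence the image $\bar\vartheta$ of $\vartheta$ with values in $V_n\otimes\big(O_n((T^{-1}))/\mathcal K\big)$ is inflated from $\SL(2,A/T^n)$. Choose the coset representatives for $T_{\pi_0}$ all congruent modulo $T^n$ to one matrix $\delta$. Their number is $\equiv1\pmod p$, so $T_{\pi_0}$ acts on inflated classes as $\delta$. Since $\delta^2/\pi_0\in\SL(2,A/T^n)$, the operator $T_{\pi_0}^2$ acts on them as $\chi_P(\pi_0)$. On the class of $\bar\vartheta$ it also acts as $\chi_Q(\pi_0)^2$. Thus $\alpha\bar\vartheta$ is a coboundary, and $\alpha\vartheta(c)\in\mathcal K$.
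\end{proof}

\subsection{End of the proof}
Let $y_m$ be the coefficient of $T^{-m}$ in $Y$, and let $\mathrm{Han}_m=\det(y_{a+a'+1})_{0\le a,a'<m}$. By Kronecker's criterion it suffices to show that $\mathrm{Han}_m=0$ for large $m$.

(i) \emph{Upper bound for the poles.} For fixed $\gamma$, the coefficient of $T^{-m}$ in $(j'/j)(\gamma^{-1},x)$ is constant on balls of radius $q^{-m-\mathrm{const}}$. The measure of such a ball is zero or $\pm g\mu(\varepsilon_l)$, where $l\le N$ and the entries of $g\in\Gamma$ have degree $O(m)$. The $m$-th coefficient of $\Pi^{-1}$ is a polynomial of degree $O(m)$ in the coefficients of $P$ and $Q$. So there is an effective divisor $D$ of $\mathcal F/L'$ such that the poles of $y_m$ are bounded by $mD$ for $m\geq 1$. Consequently the pole divisor of $\mathrm{Han}_m$ has degree $O(m^2)$.

(ii) \emph{Lower bound at $v$.} Modulo $\fm^n$ we have $1/Q\in S^{-bn}O_n[T]$. Let $t\ge0$ be minimal with $Y\in S^{-t}O_n[T]$; it exists by Lemma \ref{algebraic}. As $S^q=S(T^q)$, the equation $Y=\Ca(\psi Y)$ gives $t\le\lceil(t+2bn)/q\rceil$. Hence $t\le2bn+1$.

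Next, $Q^{(1)}Y=\Ca(PQ^{q-2}Y)$. By induction,
\[
Q^{(1)}\cdots Q^{(j)}\,Y=\Ca^j(W_jY)\qquad\text{with some } W_j\in O[T].
\]
Take $n=\lfloor(q^j-1)/2b\rfloor$, so that $t\le q^j$. Then $\Ca^j(W_jY)\in S^{-1}O_n[T]$. So the monic polynomial $SQ^{(1)}\cdots Q^{(j)}\in O[T]$ multiplies $Y$ into $O_n[T]$. For $m>\deg S+j\deg Q$, this is a linear relation modulo $\fm^n$, with one coefficient $1$, between the columns of the Hankel matrix. Thus $v(\mathrm{Han}_m)\ge n$.

Taking $j$ maximal for given $m$, we see that $v(\mathrm{Han}_m)$ grows exponentially in $m$. By (i), $\mathrm{Han}_m=0$ for large $m$. This proves Theorem \ref{solvable}. \qed

\section{The variety of solutions}\label{S5}

In this section $q>2$.

\subsection{}\label{variety}
For monic polynomials $P_1,\dots,P_{r-1}$, let
\[
V(\mathbf P)=\bigotimes_i\ \bigotimes_{P_i(z)=0}\textstyle\bigwedge^{r-i}(z),
\]
where $\bigwedge^{j}$ is the exterior power of the standard representation and roots are counted with multiplicity. Its polynomials $Z_j$ are $Z_j=\prod_{i<j}P_i^{\,j-i}$. If $Q_j=Z_jR_j$ with $R_0=R_r=1$, then
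\[
\psi_i=P_iR_{i-1}R_{i+1}/R_i^2 .
\]
Fix integers $J_1,\dots,J_{r-1}\ge0$, and put $J_0=J_r=0$. Fix integers $n_i$ that are large in terms of the $J$'s, and put
\[
N_i=(q-1)(n_i+1)+2J_i-J_{i-1}-J_{i+1},\qquad N=\textstyle\sum N_i .
\]
Let $\mathcal X$ be the variety over $L$ of triples $(\mathbf R,\mathbf P,\mathbf Y)$ such that
\begin{itemize}
\item $R_i$ is monic of degree $J_i$, and $R_1\cdots R_{r-1}$ is separable;
\item $P_i$ is monic of degree $N_i$;
\item $Y_i\ne0$ is a polynomial of degree $\le n_i$, taken up to scalars, with $\Ca(\psi_iY_i)=Y_i$.
\end{itemize}

\begin{Lemma}\label{rank}
Let $g_0$ be a polynomial of degree $m\le N'$ whose roots have multiplicity $<q$. Then $P\mapsto\Ca(Pg_0)$ maps the polynomials of degree $<N'$ onto those of degree $<\lfloor(N'+m)/q\rfloor$.
\end{Lemma}

\begin{proof}
The image lies in the stated space by \ref{cartier}. Write $g_0=\sum_{a<q}T^a\gamma_a(T^q)$. The $\gamma_a$ have no common root, and their maximal degree is $e=\lfloor m/q\rfloor$. So every polynomial of degree $<e$ is $\sum\eta_a\gamma_a$ with $\deg\eta_a<e$. It is then the image of $\sum T^{q-1-a}\eta_a(T^q)$, which has degree $<m$. For $e\le j<\lfloor(N'+m)/q\rfloor$, the image of $T^{q(j+1)-1-m}$ has degree exactly $j$.
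\end{proof}

\begin{Proposition}\label{irreducible}
The variety $\mathcal X$ is irreducible of dimension $N$.
\end{Proposition}

\begin{proof}
(i) The expression $R_i^{(1)}(\Ca(\psi_iY_i)-Y_i)$ is a polynomial of degree $<n_i+J_i$. So $\mathcal X$ is defined by $\sum(n_i+J_i)$ equations in a smooth variety of dimension $\sum(J_i+N_i+n_i)$. All its components have dimension $\ge N$.

(ii) For fixed $\mathbf R$ and $\mathbf Y$, the $i$-th set of equations is affine-linear in $P_i$. Its linear part is $P\mapsto\Ca(Pg)$ on the polynomials of degree $<N_i$, where $g=Y_iR_{i-1}R_{i+1}/R_i^2$. Write $g=f(T^q)g_0$ with $f=\prod_x(T-x^q)^{\lfloor\ord_xg/q\rfloor}$. Then $\deg g_0\le n_i+\text{const}\le N_i$, because $q>2$ and $n_i$ is large. So Lemma \ref{rank} applies.

Let $d=n_i-\deg Y_i$. Then $N_i+\deg g=q(n_i+1)-1-d$, so the rank of the linear part is
\[
n_i-\lfloor d/q\rfloor-\deg f=n_i+J_i-\epsilon,\qquad\epsilon=\lfloor d/q\rfloor+J_i+\sum_x\lfloor\ord_xg/q\rfloor .
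\]

(iii) Stratify the projective space of the $Y_i$ by $d$, by the orders at the roots of $R_{i-1}R_iR_{i+1}$, and by the multiplicities of the other roots. With $a=\ord_xY_i$, the contributions to $\epsilon$ and to the codimension of the stratum are as follows.
\[
\begin{array}{l|c|c}
x&\epsilon&\text{codimension}\\\hline
\infty&\lfloor d/q\rfloor&d\\
\text{root of }R_i&\lfloor(a-2)/q\rfloor+1&a\\
\text{root of }R_{i-1}R_{i+1}&\lfloor(a+1)/q\rfloor&a\\
\text{other root of }Y_i&\lfloor a/q\rfloor&a-1
\end{array}
\]
As $q>2$, in each row either both entries vanish or the first is smaller than the second. So the part of $\mathcal X$ over the non-open strata has dimension $<N$. Over the open stratum all the $\epsilon$ vanish, and $\mathcal X$ is a bundle of affine spaces, irreducible of dimension $N$. The assertion follows from (i).
\end{proof}

\subsection{An Eisenstein point}
Choose monic polynomials $R_i^0$ and $P_i'$ over $L$, of degrees $J_i$ and $N_i-2J_i>0$, whose roots are jointly algebraically independent over $\F$. Put
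\[
P_i^0=P_i'\,(R_i^0)^2,\qquad V^0=V(\mathbf P^0),\qquad Q_j^0=Z_j(V^0)R_j^0,\qquad e_j=\deg Q_j^0 .
\]
The associated functions $\psi_i^0=P_i'R_{i-1}^0R_{i+1}^0$ are polynomials of degree $(q-1)(n_i+1)$. We use case $0$ of \ref{setup}.

\begin{Lemma}\label{eisenstein}
There are $\Phi\in\cP_\be$ and $f\in H(V^0)$ such that $I_f(\Phi)\ne0$ and $\Phi|d_j(\pi)=\chi_{Q_j^0}(\pi)\Phi$ for all $j$ and $\pi$.
\end{Lemma}

\begin{proof}
On $\bigwedge^{r-i}$, let $\xi_0$ and $\xi_1$ be the coordinates with index sets $\{i+1,\dots,r\}$ and $\{i,i+2,\dots,r\}$. The forms $\xi_0$ and $\xi_0\otimes\xi_1-\xi_1\otimes\xi_0$ are $U$-invariant. Let $\Phi\in(V^0)^*$ be the tensor product of the first form at each root of $P_i'$ and the second at each root of $R_i^0$, over all $i$. Then $\Phi$ is invariant under $U(L[T])$. So it is a constant element of $\cP_\be$, and it has the stated eigenvalues.

We have $I_f(\Phi)=\Phi(f(s))$, where $s\in\St^\infty$ is the characteristic function of $U(T^{-1}O_\infty)$. This is the generator of $\St$ fixed by the lower triangular matrices in $G$.

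Consider the map from $V^0$ to functions on $\SL(r,L)$ that sends $v$ to $g\mapsto\Phi(gv)$. Its image is a non-zero rational representation. So it contains a non-zero function that is right invariant under the lower unitriangular group. On the big cell $UB^-$, such a function is determined up to a scalar by the weight of $\Phi$. It is therefore a multiple of $\prod_im_i^{\deg\psi_i^0}$, where $m_i$ is the principal minor in the last $r-i$ rows.

The exponents are positive multiples of $q-1$. Hence the restriction of this product to $G$ is the characteristic function of the big cell. That function generates a copy of $\St$, in which it corresponds to $s$. As $\St$ is projective, this copy lifts to $f\in\Hom_G(\St,V^0)=H(V^0)$, and $\Phi(f(s))\ne0$.
\end{proof}

\begin{Proposition}\label{modular}
Let $(\mathbf R,\mathbf P,\mathbf Y)\in\mathcal X(L)$ and $Q_j=Z_j(V(\mathbf P))R_j$. Then $\chi_{\mathbf Q}$ is an eigensystem of $H(V(\mathbf P))$.
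\end{Proposition}

\begin{proof}
(i) Let $\widetilde P_i$ be monic of degree $N_i$, with indeterminate roots $\tilde z_1,\dots,\tilde z_N$ in all. Let $\mathcal A=L[\tilde z]$, and let $\widetilde L$ be an algebraic closure of its quotient field. The space $\cP_\be$ is defined over $\mathcal A$. Let $\mathcal H$ be the image of the free $\mathcal A$-module $H(V(\widetilde{\mathbf P}))$ under the map $f\mapsto I_f$ to $\Hom_{\mathcal A}(\cP_\be,\mathcal A)$.

The module $\mathcal H$ is finitely generated and torsion-free. By Lemma \ref{hecke}, the $T_{\pi,j}$ with $\deg\pi$ large act on it. They generate a finite torsion-free $\mathcal A$-algebra $\mathbb T$. By Lemma \ref{eisenstein}, $\chi_{\mathbf Q^0}$ is a point of $\operatorname{Spec}\mathbb T$ above the roots of $\mathbf P^0$.

A minimal prime of $\mathbb T$ below this point meets $\mathcal A$ in zero. So it gives an eigensystem $\tilde\chi$ of $\mathcal H\otimes\widetilde L$, and there is a place $\widetilde L\to L$ that takes $\widetilde{\mathbf P}$ to $\mathbf P^0$ and $\tilde\chi$ to $\chi_{\mathbf Q^0}$. The system $\tilde\chi$ occurs in $H(V(\widetilde{\mathbf P}))$ over $\widetilde L$, and also in the dual of $\cP_\be$. By Proposition \ref{expansion}(i), it is given by polynomials $Z_j\widetilde R_j$ with $\deg\widetilde R_j=J_j$.

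(ii) By \ref{special}, $\widetilde R_j$ reduces to a polynomial $R_j'\sim R_j^0$ of degree $J_j$. By Lemma \ref{equiv}, $\nu_w(R_j')=1$ for each of the $J_j$ roots $w$ of $R_j^0$. These roots lie in distinct orbits. Hence $R_j'$ has exactly one root in each of these orbits, and this root is $w$. So $R_j'=R_j^0$.

It follows that $\prod\widetilde R_j$ is separable. Moreover each $\tilde\psi_i=\widetilde P_i\widetilde R_{i-1}\widetilde R_{i+1}/\widetilde R_i^2$ satisfies the hypotheses of Lemma \ref{solutions}(ii). Indeed, a violation would reduce to an algebraic relation between the roots of the $R_j^0$ and the $P_j'$. By Theorem \ref{solvable} and Lemma \ref{solutions}, there are polynomials $\widetilde Y_i$ with $(\widetilde{\mathbf R},\widetilde{\mathbf P},\widetilde{\mathbf Y})\in\mathcal X(\widetilde L)$.

(iii) The coefficients of $\widetilde{\mathbf P}$ have transcendence degree $N$ over $L$. By Proposition \ref{irreducible}, the point just constructed is the generic point of $\mathcal X$. So some place $\widetilde L\to L$ takes it to the given point $(\mathbf R,\mathbf P,\mathbf Y)$. This place takes $\tilde\chi$ to $\chi_{\mathbf Q}$, and we conclude by \ref{special}.
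\end{proof}

\section{The reciprocity law}\label{S6}

We return to $L=C_\infty$. Propositions \ref{cusp} and \ref{expansion}(i) and Theorem \ref{solvable} give the first half of the law.

\begin{Theorem}\label{necessary}
Let $0\ne f\in S_{k,\ell}$ be a Hecke eigenform of rank $r$. There are monic polynomials $Q_1,\dots,Q_r\in C_\infty[T]$, with $Q_r=(T-\theta)^k$ and $\deg Q_i\equiv i\ell\pmod{q-1}$, such that $T_{\pi,i}f=\chi_{Q_i}(\pi)f$ for almost all $\pi$. With $Q_0=1$, each of the equations
\[
\Ca\big(Q_{i-1}Q_{i+1}Q_i^{-2}\,Y_i\big)=Y_i\qquad(1\le i<r)
\]
has a non-zero solution in $C_\infty(T)$. \qed
\end{Theorem}

\subsection{}\label{admissible}
Call positive integers $a_1<\dots<a_r$ \textbf{admissible} if, in each position of the expansion to base $p$, the digits of $a_r-1,\dots,a_1-1$ form a sequence of the shape
\[
(p-1,\dots,p-1,\,b,\,0,\dots,0),\qquad0\le b\le p-1 .
\]
Let $k=\sum a_i$. By \cite{Do}, $(a_r-1,\dots,a_1-1)$ is then the highest weight of a composition factor of $\Sym^{k-r}$, and hence of $D^{k-r}$. Write $L(\lambda)$ for the irreducible representation of highest weight $\lambda$. For $\lambda=(a_r,\dots,a_1)$, the module $L(\lambda)(\theta)$ is therefore a subquotient of $V_k$.

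\begin{Theorem}\label{converse}
Let $q>2$, and let $a_1<\dots<a_r$ be admissible with sum $k$. Let $R_1,\dots,R_{r-1}\in C_\infty[T]$ be monic polynomials whose product is separable and has no root in the orbit of $\theta$. Put $R_0=R_r=1$ and
\[
Q_i=(T-\theta)^{a_1+\dots+a_i}R_i,\qquad\psi_i=(T-\theta)^{a_{i+1}-a_i}R_{i-1}R_{i+1}/R_i^2 .
\]
Consider the following statements.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is $0\ne f\in S_k$ with $T_{\pi,i}f=\chi_{Q_i}(\pi)f$ for all $i$ and almost all $\pi$.
\item For $1\le i<r$, the number $q-1$ divides $\deg\psi_i$, and $\Ca(\psi_iY_i)=Y_i$ has a non-zero rational solution.
\item The same as \textup{(b)}, with polynomial solutions.
\end{enumerate}
Then \textup{(c)} $\Rightarrow$ \textup{(a)} $\Rightarrow$ \textup{(b)}, and $f$ has type $\deg Q_1$.

Suppose moreover that the $R_i$ are in \textbf{general position}: the roots of $R_1\cdots R_{r-1}$ are transcendental over $\F$ and lie in distinct orbits, and $\chi_{\psi_i}(\pi)\ne1$ for all $i$ and $\pi$. Then \textup{(a)}, \textup{(b)} and \textup{(c)} are equivalent.
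\end{Theorem}

\begin{proof}
(i) The implication (a) $\Rightarrow$ (b) and the type follow from Theorem \ref{necessary} and Lemma \ref{equiv}. In general position, (b) $\Rightarrow$ (c) is Lemma \ref{solutions}(ii).

(ii) Assume (c). For a large integer $s$ put
\[
W=\prod_{0\le j<s}(T-\theta^{q^{-j}}),\qquad P_i=(T-\theta)^{a_{i+1}-a_i}\,W(T^q)/W(T).
\]
Since $a_{i+1}>a_i$, each $P_i$ is a polynomial, and its degree grows with $s$. The polynomial $WY_i$ is a solution for $P_iR_{i-1}R_{i+1}/R_i^2$. So for large $s$ we have a point of a variety $\mathcal X$ as in \ref{variety}. As $P_i\sim(T-\theta)^{a_{i+1}-a_i}$, Proposition \ref{modular} shows that $\chi_{\mathbf Q}$ is an eigensystem of $H(V)$, where
\[
V=V(\mathbf P)\otimes{\det}^{a_1}(\theta).
\]

(iii) All sites of $V$ are of the form $\eta^{q^j}$ with $\eta=\theta^{q^{-s}}$ and $j\ge0$. On matrices over $A$, evaluation at $\eta^{q^j}$ is a Frobenius twist of evaluation at $\eta$. So $V$ is the evaluation at $\eta$ of a polynomial representation with highest weight $q^s\lambda$, where $\lambda=(a_r,\dots,a_1)$. By \ref{special}, $\chi_{\mathbf Q}$ occurs in $H(L(\lambda')(\eta))$ for some $\lambda'\le q^s\lambda$.

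By Proposition \ref{expansion}(i) and Lemma \ref{equiv}, for all $i$,
\[
a_1+\dots+a_i=\nu_\theta(Q_i)\ \ge\ q^{-s}(\lambda'_r+\dots+\lambda'_{r-i+1}).
\]
The dominance $\lambda'\le q^s\lambda$ gives the opposite inequalities. Hence $\lambda'=q^s\lambda$, and $L(\lambda')(\eta)=L(\lambda)(\theta)$ on matrices over $A$. By \ref{admissible} and Proposition \ref{cusp}, $\chi_{\mathbf Q}$ occurs in $S_k$.
\end{proof}

\begin{Corollary}\label{example}
Let $r\ge2$, $1\le j\le q-2$ and $p\nmid j(j+1)$. For almost all $\pi$, the eigenvalue of $T_{\pi,i}$ on $\Delta g_1^j$ is
\[
\pi(\theta)^{j(q-1)-1}\,\pi\big((j+1)\theta^q-j\theta\big)\quad(i=1),\qquad\pi(\theta)^{q^i-1+j(q-1)}\quad(2\le i\le r).
\]
\end{Corollary}

\begin{proof}
Take $a_1=j(q-1)-1$, $a_2=q^2$, and $a_i=q^i-q^{i-1}$ for $i\ge3$. To base $q$, the digits of $a_r-1,\dots,a_1-1$ are
\begin{itemize}
\item $(q-1,\dots,q-1,q-j-2)$ in position $0$;
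\item $(q-1,\dots,q-1,j-1)$ in position $1$;
\item of the shape $(q-1,\dots,q-1,q-2,0,\dots,0)$ in positions $2,\dots,r-1$.
\end{itemize}
So the $a_i$ are admissible, with sum $k=q^r-1+j(q-1)$.

Let $w=(j+1)\theta^q-j\theta$, which is not in the orbit of $\theta$. Take $R_1=T-w$, and $R_i=1$ for $i\ge2$. For $i\ge2$, the function $\psi_i$ is a polynomial of positive degree divisible by $q-1$, so Lemma \ref{solutions}(i) applies. For $i=1$ we have $a_2-a_1=(j+1)+(q-j)q$. With $Y=(T-\theta^q)^{q-j}$ this gives
\[
\psi_1Y=\psi'\,Y(T^q),\qquad\psi'=\frac{(T-\theta)^{j+1}(T-\theta^q)^{q-j}}{(T-w)^2}.
\]
The residue of $\psi'$ at $w$ vanishes, because $(j+1)/(w-\theta)=j/(w-\theta^q)$. Hence $\Ca(\psi')$ is a polynomial. As $\psi'$ is monic of degree $q-1$, we get $\Ca(\psi')=1$, and so $\Ca(\psi_1Y)=Y$.

Theorem \ref{converse} now yields an eigenform in $S_{k,0}$ with the stated eigenvalues. This space is spanned by $\Delta g_1^j$.
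\end{proof}

\begin{Remarks}\label{final}
(i) Let $q>2$, and take all $R_i=1$. By Lemma \ref{solutions}(i), any admissible $a_i$ that are congruent to each other modulo $q-1$ give a cusp form with eigenvalues $\pi(\theta)^{a_1+\dots+a_i}$. The choices $a_i=q^{i-1}$ and $a_i=q^i-q^{i-1}$ give the eigenvalues of $h$ and $\Delta$ found in \cite{Ge25}. The choice $(1,q,\dots,q^{r-2},q^n)$ with $n\ge r-1$ gives the weights and eigenvalues of \cite{GU}.

(ii) For $q=3$, $r=2$, $j=1$ and $\pi=T$, the formula of Corollary \ref{example} gives $2\theta^4+2\theta^2$. The same value results from the expansion $\Delta g_1=-t^2+(\theta^3-\theta)t^4+\cdots$ in the normalization of \cite{Ge88}.

(iii) The proof of Theorem \ref{converse} shows that (c) implies the occurrence of $\chi_{\mathbf Q}$ in $H(L(\lambda)(\theta))$ for all $0\le a_1<\dots<a_r$. Admissibility serves only to pass from these vector-valued forms to scalar ones. We do not claim that it is necessary.

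(iv) Theorem \ref{necessary} has no exceptions, but the converse remains open in three situations: for $q=2$, for weights with $a_i=a_{i+1}$, and when $R_1\cdots R_{r-1}$ has multiple roots or roots in the orbit of $\theta$. In the last situation we expect further local conditions when $r\ge3$, as in the Gaudin model.
\end{Remarks}

\end{document}
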